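\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\TV}{\mathsf{d_{TV}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\title{Reductions from sparse PCA that determine\\ the time exponent of tensor PCA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Below its spectral threshold, order-$r$ tensor PCA in dimension $n$ can be solved in time $e^{\ell}$ once the signal exceeds roughly $n^{r/4}\ell^{1/2-r/4}$. We show that this entire curve is optimal among all algorithms, provided that the subexponential algorithm of Ding, Kunisky, Wein and Bandeira for a \emph{matrix} problem, sparse PCA, is optimal when the dimension is polynomially larger than the sample size. The proof is a reduction from matrices to tensors of every order that loses nothing in the exponent of $\ell$. We obtain the following.
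\begin{enumerate}
\item Tensor PCA with signal $n^{\gamma}$, where $1/2<\gamma<r/4$, has time complexity $\exp(n^{(r-4\gamma)/(r-2)+o(1)})$. Under the corresponding hypothesis for the rectangular sparse rank-one submatrix model, the exponent is also determined at every sparsity, and subexponential lower bounds follow for sparse single-index models.
\item Under the second hypothesis, the lower bound for dense spikes holds for a broad class of noise densities that need not be smooth, including the Laplace density. This universality has a limit: for a density with finite Fisher information, a polynomial-time algorithm succeeds polynomially below $n^{r/4}$.
\end{enumerate}
\end{abstract}

\section{Introduction and background}

Suppose that we are shown $m$ independent vectors in $\R^n$. Most are standard Gaussian, but an unknown set of $K$ of them have been shifted by $\pm w$ for an unknown vector $w$. Stacked as rows, they form the matrix
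\begin{equation}\label{eq:source}
Y=sw^\top+G,\qquad s\in\{0,\pm1\}^m,\quad \|s\|_0=K,\quad G_{bi}\overset{\text{i.i.d.}}{\sim}\cN(0,1).
\end{equation}
When $w$ is Gaussian, the columns of $Y$ are the samples of a sparse PCA problem. We ask two questions.
\begin{enumerate}
\item[(Q1)] Can we turn $Y$ into an instance of tensor PCA~\cite{MR14},
\begin{equation}\label{eq:target}
T=\lambda v^{\otimes r}+W,\qquad W_{i_1\dots i_r}\overset{\text{i.i.d.}}{\sim}\cN(0,1),
\end{equation}
with the unknown direction $v=w/\|w\|$ as its spike?
\item[(Q2)] Can $\lambda$ be made so large that any improvement on the known running times for $T$ improves the known running times for $Y$?
\end{enumerate}

A short calculation suggests that both answers are positive. Write $\mu=\|w\|$. Spectral methods stop working on $Y$ at $K\mu^2\approx\sqrt{mn}$. Below that point the best known algorithm guesses about $\ell=n/\mu^4$ of the shifted rows~\cite{DKWB24}. For even $r$, the normalized $r$-th empirical moment of the rows contains $v^{\otimes r}$ with coefficient
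\[
\frac{K\mu^r}{\sqrt m}\approx\sqrt n\,\mu^{r-2}=n^{r/4}\ell^{1/2-r/4}.
\]
This is exactly the signal that level $\ell$ of the sum-of-squares and Kikuchi hierarchies needs~\cite{BGL17,RRS17,WEM19}.

The empirical moment is not itself an instance of~\eqref{eq:target}. Its noise is neither Gaussian nor independent across entries, and for odd $r$ the random signs cancel its signal. We remove both obstacles. As a result, two tradeoffs that were conjectured separately, and are attained by different algorithms, are linked by a reduction.

\subsection{Motivating examples}

\paragraph{Motivation 1.} Reduction-based lower bounds for tensor PCA usually start from hypergraph planted clique~\cite{ZX18,BB20,LBP25}. That problem is solvable in quasi-polynomial time, so it cannot explain why tensor PCA appears to need time $\exp(n^{\kappa})$, let alone predict $\kappa$. Lou, Bresler and Pananjady~\cite{LBP25} pointed out this limitation of planted clique for submatrix models and proposed Gaussian rank-one sources as a remedy. Can such a source give the correct exponent for tensors?

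\paragraph{Motivation 2.} The same authors showed that the polynomial-time barrier for tensor PCA survives when Gaussian noise is replaced by sufficiently smooth noise. Their method does not reach Laplace or uniform noise. For which noise laws is the whole time--signal curve the same as in the Gaussian case?

\paragraph{Motivation 3.} They also confirmed the $k$-to-$k^2$ gap for sparse phase retrieval in part of its phase diagram. How much time is needed inside that gap, and for links of higher degree?

\subsection{Setup and contributions}

We use two kinds of prior for $v$. The \emph{flat prior} with sparsity $k$ is uniform on vectors with exactly $k$ nonzero entries, each equal to $\pm1/\sqrt k$. The case $k=n$ is the \emph{Rademacher prior}. The \emph{spherical prior} is uniform on the unit sphere, and for it we set $k=n$ in all formulas. Define
\begin{equation}\label{eq:curve}
\lambda_\star(\ell)=\sqrt{\ell}\,\min\Big\{\frac n\ell,\frac{k^2}{\ell^2}\Big\}^{r/4}.
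\end{equation}

\paragraph{Main contributions.}
\begin{itemize}
\item[(i)] \textbf{Reductions.} Theorem~\ref{thm:reduction} maps~\eqref{eq:source} to~\eqref{eq:target} in polynomial time and with small total variation error, uniformly over the spike. Lemma~\ref{lem:signs} restores the signal at odd orders by a search that fits within the time budget.
\item[(ii)] \textbf{Tight lower bounds.} Under the corresponding matrix hypothesis, Theorem~\ref{thm:main} rules out every algorithm with running time $e^\ell$ when $\lambda$ is polynomially below $\lambda_\star(\ell)$. Known algorithms succeed polynomially above it, so the time exponent is determined (Corollary~\ref{cor:exponent}).
\item[(iii)] \textbf{Other observation models.} Theorem~\ref{thm:noise} extends the dense curve to nonsmooth noise, and Proposition~\ref{prop:counter} shows that finite Fisher information is not enough. Corollary~\ref{cor:glm} treats single-index models.
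\end{itemize}

\subsection{Related work}

\paragraph{Lower bounds by reduction.} Reductions from planted clique to matrix problems are well developed~\cite{BR13,MW15,BBH18}. The reductions to tensor PCA in~\cite{ZX18,BB20} start from a hypergraph problem, and its relation to the graph problem was posed as an open question in~\cite{LZ20}. Bresler and Harbuzova~\cite{BH26} recently reduced noisy XOR to tensor PCA. Their maps preserve proximity to the polynomial-time threshold. They start from a higher order and double the exponent of the distance to the threshold, so they do not yield the curve~\eqref{eq:curve}. We know of no earlier reduction that does.

The closest relatives of our construction are the reductions from the spiked covariance model to the spiked Wigner model~\cite{BB19,BH25}, which form a second moment. Moment tensors are a standard algorithmic tool for mixtures~\cite{AGHKT14}, and their Gaussian limits are studied in~\cite{Mik22}. The parallel between tensor PCA and mixture-type problems is developed in~\cite{DH24}. We also borrow Gaussian cloning and two-point rejection kernels from~\cite{MW15,BBH18}, and the search over small signed supports from~\cite{DKWB24,HSV20}.

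\paragraph{Lower bounds for restricted algorithms.} The curve~\eqref{eq:curve} is known to be optimal for low-degree polynomials, in the dense case~\cite{KWB19} and in the sparse case~\cite{CD21}. Sum-of-squares lower bounds appear in~\cite{HKPRSS17}, and a sharp analysis of Kikuchi matrices in~\cite{KX26}. Kunisky~\cite{Kun25} proved noise universality for functions of low coordinate degree. Results of this kind do not automatically extend to all algorithms; see~\cite{Mao26}.

\subsection{Notation and organization}

The order $r\ge2$ is fixed. We write $\|\cdot\|$ for the Euclidean or Frobenius norm and $\|\cdot\|_{\op}$ for the operator norm. The letters $G,W,Z$ denote arrays of independent $\cN(0,1)$ entries, and $y_b$ is row $b$ of $Y$.

Asymptotic statements refer to sequences of parameters along which $n\to\infty$. A \emph{power of $n$} is a quantity $n^{c+o(1)}$ with $c$ constant, and $\ell$ is always an integer. Algorithms are randomized and know the parameters. They may use real arithmetic and may sample and evaluate the noise laws involved. An algorithm achieves \emph{weak recovery} if, with probability bounded away from zero, it outputs a unit vector $\hat v$ with $|\ip{\hat v}{v}|\ge n^{-o(1)}$. The \emph{advantage} of a test is its power minus its type I error.

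Section~\ref{sec:reductions} describes the reductions and Section~\ref{sec:applications} their consequences. Section~\ref{sec:discussion} discusses what remains open. Proofs are in Sections~\ref{sec:proofs2} and~\ref{sec:proofs3}, and Appendix~\ref{app:lowdeg} gives evidence for the hypothesis.

\section{Reductions from a Gaussian matrix source}\label{sec:reductions}

Three elementary operations will be used repeatedly.

\begin{lemma}\label{lem:basic}
Let $X=M+G\in\R^{m\times n}$ with $M$ fixed and unknown.
\begin{enumerate}
\item[(a)] From $X$ one can generate $J$ independent copies of $M/\sqrt J+G$.
\item[(b)] If $A\in\R^{D\times m}$ and $\|A\|_{\op}\le1$, then $AX+(I-AA^\top)^{1/2}Z$ has the law of $AM+W$.
\item[(c)] For $\alpha\in[0,1]$, the matrix $\alpha X+\sqrt{1-\alpha^2}Z$ has the law of $\alpha M+G$.
\end{enumerate}
\end{lemma}

We call (a) \emph{cloning} and (c) \emph{attenuation}.

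\subsection{From a matrix to a tensor}

The reduction $\mathcal R_c$ takes a vector of signs $c\in\{\pm1\}^m$ and independent copies $Y^{(1)},\dots,Y^{(r)}$ of $sa^\top+G$. Such copies are obtained from~\eqref{eq:source} by cloning, with $a$ a multiple of $w$.

\paragraph{Step 1: Build a linear map from the first $r-1$ copies.} Let $A\in\R^{n^{r-1}\times m}$ have columns
\[
A_b=c_b\,y_b^{(1)}\otimes\cdots\otimes y_b^{(r-1)}.
\]
If $\|A\|_{\op}^2>2m$, output the zero tensor.

\paragraph{Step 2: Apply it to the last copy and complete the covariance.} Otherwise output
\[
\mathcal R_c=\frac{1}{\sqrt{2m}}\Big(AY^{(r)}+(2mI-AA^\top)^{1/2}Z\Big),
\]
read as a tensor of order $r$.

\medskip
Given $A$, the noise in the output is exactly standard Gaussian, so no central limit theorem is needed. The only remaining error is in the mean. It comes from the $K$ shifted rows and is negligible when $m$ is large.

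\begin{theorem}\label{thm:reduction}
The map $\mathcal R_c$ runs in time polynomial in $m$ and $n$. For every $s\in\{0,\pm1\}^m$ with $K$ nonzero entries, every $a\in\R^n$ with $\|a\|^2\le n$, and every $c\in\{\pm1\}^m$,
\[
\TV\Big(\mathcal R_c,\ \frac{\sigma}{\sqrt{2m}}\,a^{\otimes r}+W\Big)\le C_r\Big(\sqrt{\frac{Kn^r}{m}}+\frac{n^{2r}}{m}\Big),\qquad \sigma=\sum_{b=1}^m c_bs_b^r,
\]
where $C_r$ depends only on $r$.
\end{theorem}

\subsection{Odd orders}

For even $r$, the choice $c=\mathbf 1$ gives $\sigma=K$. For odd $r$, we need signs $c$ that are correlated with $s$. A correct guess of $\ell$ shifted rows provides them.

\begin{lemma}\label{lem:signs}
Let $Y',Y''$ be independent copies of $sa^\top+G$, and fix $B\subseteq\supp(s)$ of size $\ell\le n$. Put
\[
h=\sum_{b\in B}s_by_b',\qquad c_b=\sgn\ip{y_b''}{h},\qquad t=\|a\|^2\sqrt{\ell/n}.
\]
If $t\le1$, then $\sum_bc_bs_b\ge Kt/24$ with probability at least $1-e^{-\ell\|a\|^2/8}-e^{-n/2}-e^{-Kt^2/1152}$.
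\end{lemma}

A guess with $t\gg1$ would solve the source problem outright. We will take $t$ to be a very small negative power of $n$. Such a guess is cheap enough to enumerate and still recovers almost all of the signal.

\subsection{Changing the noise}

\begin{definition}
A positive density $p$ on $\R$ is \emph{regular} if $\log p$ is locally Lipschitz and its Lipschitz constant $M(x)$ on $[x-1,x+1]$ satisfies $\E_{\xi\sim p}M(\xi)^j<\infty$ for all $j\ge 1$.
\end{definition}

The Gaussian, logistic and Student densities are regular. So is $p(x)\propto e^{-|x|^q}$ for every real $q\ge1$, which includes the Laplace density. The next lemma is a version of the two-point rejection kernel of~\cite{BBH18}.

\begin{lemma}\label{lem:twopoint}
Let $p$ be regular, $0<\Delta\le1/2$ and $0<\omega\le1$. Suppose we observe a random sign $\chi$ with $\E\chi=\omega z$, where $z\in\{\pm1\}$ is unknown. Using $n$ rounds of rejection sampling, one can output a variable whose law is, for every $j\ge1$, within total variation distance
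\[
C_{p,j}\,\omega^{-1}(\Delta/\omega)^j+(3/4)^n
\]
of $p(\cdot-\Delta z)$.
\end{lemma}

\section{Applications to time--signal tradeoffs}\label{sec:applications}

In~\eqref{eq:source}, let $s$ be uniform among sign vectors with $K$ nonzero entries. In the \emph{spherical version} of the source, $w\sim\cN(0,\mu^2I_n/n)$. In the \emph{flat version}, $w/\mu$ is drawn from the flat prior with sparsity $k$.

\begin{conjecture}\label{conj}
Let $m,K,k,\mu,\ell$ be powers of $n$. Suppose that, for some constant $c>0$, we have $n^c\le\ell\le n^{-c}\min\{k,K\}$ and
\begin{equation}\label{eq:hard}
\mu^4\Big(\frac{K^2}{m}+\ell\Big)\Big(\frac1n+\frac{\ell}{k^2}\Big)\le n^{-c}.
\end{equation}
Then no algorithm with running time $e^\ell$ recovers $\supp(s)$ from $Y$ with probability tending to one.
\end{conjecture}

The \emph{detection form} of the conjecture says instead that no such algorithm distinguishes $Y$ from $G$ with advantage bounded away from zero.

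The spherical version is ordinary sparse PCA. The columns of $Y$ are $n$ samples from $\cN(0,I_m+\theta uu^\top)$, with $u=s/\sqrt K$ and $\theta=K\mu^2/n$. Condition~\eqref{eq:hard} then says that $n\theta^2\ll m$ and $\ell\ll K^2/(n\theta^2)$. So the conjecture asserts that, below the spectral threshold, the algorithm of~\cite{DKWB24} has the optimal exponent. The flat version is the rectangular form of the sparse rank-one submatrix model used as a source in~\cite{LBP25}.

The discussion in~\cite{DKWB24} centers on $m\asymp n$, whereas \emph{we use the conjecture at $m=n^{2r+4}$}. Polynomially unequal sides also appear in the bipartite planted clique conjecture of~\cite{BB20}. Appendix~\ref{app:lowdeg} shows that the low-degree evidence holds at every aspect ratio.

\subsection{Tensor PCA with Gaussian noise}

\begin{theorem}\label{thm:main}
Fix $r\ge2$ and $\epsilon>0$. Let $k,\ell,\lambda$ be powers of $n$ with
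\[
n^\epsilon\le\ell\le n^{-\epsilon}k\qquad\text{and}\qquad\lambda\le n^{-\epsilon}\lambda_\star(\ell).
\]
Consider model~\eqref{eq:target} with the spherical or the flat prior.
\begin{enumerate}
\item[(a)] Under the corresponding version of Conjecture~\ref{conj}, no algorithm with running time $e^\ell$ achieves weak recovery.
\item[(b)] Let $r$ be even and assume the corresponding detection form. Then no test with running time $e^\ell$ distinguishes $T$ from $W$ with advantage bounded away from zero uniformly over signal strengths in $[\lambda,2\lambda]$. For flat priors this holds at the single strength $\lambda$.
\end{enumerate}
\end{theorem}

Part (a) assumes only that \emph{exact} recovery is hard in the source, and rules out \emph{weak} recovery in the target.

For $r\ge3$, known algorithms match this bound. Sum-of-squares and Kikuchi algorithms recover the spike in time $n^{O(\ell)}$ when $\lambda\ge n^{r/4}\ell^{1/2-r/4}\operatorname{polylog}n$~\cite{HSS15,BGL17,RRS17,WEM19,Has20}. For flat priors, \cite[Theorem~1]{CD21} finds the support in time $O(n^{r+\ell})$ when $\lambda\ge C_r\sqrt{\ell(k/\ell)^r\log n}$. The former algorithms can then be run on that support, using a cloned copy. Comparing exponents gives the following.

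\begin{corollary}\label{cor:exponent}
Let $r\ge3$, $k=n^{\beta+o(1)}$ and $\lambda=n^{\gamma+o(1)}$, where $\beta/2<\gamma<\min\{r/4,r\beta/2\}$. Set
\[
\kappa_\star=\min\Big\{\frac{r-4\gamma}{r-2},\ \frac{r\beta-2\gamma}{r-1}\Big\}.
\]
Weak recovery is possible in time $\exp(n^\kappa)$ for every $\kappa>\kappa_\star$. Under the corresponding version of Conjecture~\ref{conj}, it is impossible in that time for every $\kappa<\kappa_\star$.
\end{corollary}

The range of $\gamma$ is the whole interval between the statistical and the polynomial-time thresholds. For example, dense tensor PCA of order three with $\lambda=n^{0.6}$ takes time $\exp(n^{0.6+o(1)})$.

\subsection{Tensor PCA with non-Gaussian noise}

Now let the entries of $W$ in~\eqref{eq:target} be independent with a fixed density $p$. Lower bounds for this model also apply to symmetric noise, since one can discard all entries whose indices are not sorted.

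\begin{theorem}\label{thm:noise}
Let $p$ be regular, $r\ge3$ and $k=n$. Let $\ell,\lambda$ be powers of $n$ with $n^\epsilon\le\ell\le n^{1-\epsilon}$.
\begin{enumerate}
\item[(a)] Assume the flat version of Conjecture~\ref{conj}. If $\lambda\le n^{-\epsilon}\lambda_\star(\ell)$, then no algorithm with running time $e^\ell$ achieves weak recovery, under either the Rademacher or the spherical prior.
\item[(b)] If $\lambda\ge n^{\epsilon}\lambda_\star(\ell)$, then weak recovery under the Rademacher prior is possible in time $e^\ell$.
\end{enumerate}
\end{theorem}

A spherical spike produces a continuum of entry means, which is why entrywise reductions have required smooth noise. We avoid this by letting the reduction choose the magnitudes $|v_i|$ itself. Only the signs stay hidden, so each entry has two possible means.

One might expect finite Fisher information to be the right condition for universality. It is not sufficient.

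\begin{proposition}\label{prop:counter}
Let $p(x)\propto(1-x^2)^\nu$ on $(-1,1)$ with $\nu\ge0$, and let $v$ be Rademacher. There is a constant $C_\nu$ such that, if
\[
\lambda\ge C_\nu\, n^{r/2}\Big(\frac{\log n}{n^{r-1}}\Big)^{1/(\nu+1)},
\]
then a polynomial-time algorithm recovers $\pm v$ with probability tending to one.
\end{proposition}

For $\nu=3/2$, the density is continuously differentiable on $\R$ and has finite Fisher information. The algorithm then succeeds at $\lambda=n^{(r+4)/10+o(1)}$, which is polynomially below $n^{r/4}$ for every $r\ge3$. The case $\nu=0$ shows that the Gaussian barrier also fails for uniform noise. The algorithm is Gaussian elimination over $\mathbb F_2$, the familiar exception to low-degree predictions.

\subsection{Sparse single-index models}

Let $\mathrm{He}_r$ be the probabilists' Hermite polynomial. We observe $N$ independent samples
\begin{equation}\label{eq:glm}
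y_i=\eta\,\mathrm{He}_r(\ip{x_i}{v})+\zeta_i,\qquad x_i\sim\cN(0,I_n),\quad\zeta_i\sim\cN(0,1).
\end{equation}

\begin{corollary}\label{cor:glm}
Let $k,\ell,N,\eta$ be powers of $n$ with $n^\epsilon\le\ell\le n^{-\epsilon}k$. Suppose that
\[
N\ge n^\epsilon\min\{n,k^2/\ell\}^r\qquad\text{and}\qquad\eta\sqrt N\le n^{-\epsilon}\lambda_\star(\ell).
\]
Under the version of Conjecture~\ref{conj} corresponding to the prior, no algorithm with running time $e^\ell$ achieves weak recovery in~\eqref{eq:glm}.
\end{corollary}

For $r=2$, adding $\eta$ to each response gives sparse phase retrieval with signal $\sqrt\eta\,v$. Take $n\ge k^2$ and suppose that $k\ll N\eta^2\ll k^2$ and $\eta^2\ll N^{-1/2}$, each by a polynomial factor. The corollary shows that the logarithm of the running time must be at least $n^{-o(1)}k^2/(N\eta^2)$. This applies without the restriction $k=o(N^{1/6})$ of~\cite{LBP25}, although under a different hypothesis.

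\section{Discussion}\label{sec:discussion}

We have shown that the time--signal curve of tensor PCA, at every order, follows from the corresponding curve for a rank-one matrix model. Read in the other direction, the reduction is unconditional. An algorithm that beats the Kikuchi exponent at any one order and signal strength yields a sparse PCA algorithm that beats the exponent of~\cite{DKWB24}.

Three limitations remain. First, our source is a very tall matrix, and we do not know how to derive the same exponents from the square case. Second, at odd orders we prove hardness of recovery but not of detection, because our search over guesses relies on checking a candidate solution. Third, Corollary~\ref{cor:glm} needs a polynomially small signal per sample. Tight reductions to single-index models at constant signal-to-noise ratio appear to need a different idea.

\section{Proofs of results from Section~\ref{sec:reductions}}\label{sec:proofs2}

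We use the bound $\TV(\cN(x,I),\cN(x',I))\le\|x-x'\|/2$ throughout.

\subsection{Proof of Lemma~\ref{lem:basic}}

For (a), apply a $J\times J$ orthogonal matrix with first column $\mathbf 1/\sqrt J$ to the tuple $(X,Z_2,\dots,Z_J)$. For (b), the noise columns are independent and Gaussian with covariance $AA^\top+(I-AA^\top)=I$. Part (c) is the case $A=\alpha I$. \qed

\subsection{Proof of Theorem~\ref{thm:reduction}}

The running time is clear. By taking $C_r\ge2^{r/2}$, we may assume that $K(2n)^r\le m$, since otherwise the bound exceeds one.

The columns $A_b$ are independent. For any row $y$ of a copy, $\|y\|^2$ has mean at most $2n$ and variance at most $6n$, so $\E\|y\|^4\le10n^2$. Therefore
\begin{equation}\label{eq:moments}
\E\|A_b\|^2\le(2n)^{r-1},\qquad\E\|A_b\|^4\le(10n^2)^{r-1}.
\end{equation}

\paragraph{Step 1 rarely fails.} We have $\E A_bA_b^\top=(I+s_b^2aa^\top)^{\otimes(r-1)}$. Hence
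\[
\|\E AA^\top\|_{\op}\le m+K(2n)^{r-1}\le3m/2.
\]
By independence and~\eqref{eq:moments}, $\E\|AA^\top-\E AA^\top\|^2\le m(10n^2)^{r-1}$. Markov's inequality gives
\[
\P\big(\|A\|_{\op}^2>2m\big)\le4(10n^2)^{r-1}/m.
\]

\paragraph{The conditional mean is nearly correct.} Condition on $A$ with $\|A\|_{\op}^2\le2m$. Since $Y^{(r)}$ is independent of $A$, Lemma~\ref{lem:basic}(b) shows that the output has the law of $(As)\otimes a/\sqrt{2m}+W$. The vector $As$ is a sum of $K$ independent terms, and
\[
\E As=\sum_bc_bs_b(s_ba)^{\otimes(r-1)}=\sigma a^{\otimes(r-1)},\qquad\E\|As-\E As\|^2\le K(2n)^{r-1}.
\]
By convexity of total variation, the distance in the theorem is at most
\[
\P\big(\|A\|_{\op}^2>2m\big)+\frac{\|a\|\,\E\|As-\E As\|}{2\sqrt{2m}}\le\frac{4(10n^2)^{r-1}}{m}+\sqrt{\frac{K(2n)^r}{m}}.
\]
This proves the claim. \qed

\subsection{Proof of Lemma~\ref{lem:signs}}

Write $h=\ell a+\sqrt\ell\,g$ with $g\sim\cN(0,I_n)$. Except with probability $e^{-\ell\|a\|^2/8}+e^{-n/2}$, we have
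\[
\ip{h}{a}\ge\ell\|a\|^2/2\qquad\text{and}\qquad\|g\|\le2\sqrt n.
\]
Since $\ell\|a\|^2=t\sqrt{\ell n}\le n$, these imply $\|h\|\le3\sqrt{\ell n}$ and $\ip{h}{a}/\|h\|\ge t/6$.

Given such an $h$, the signs $c_bs_b$ for $b\in\supp(s)$ are independent. Each has mean at least $2\Phi(t/6)-1\ge t/12$, where $\Phi$ is the standard normal distribution function. By Hoeffding's inequality, their sum is below $Kt/24$ with probability at most $e^{-Kt^2/1152}$. \qed

\subsection{Proof of Lemma~\ref{lem:twopoint}}

Let $p_\pm=p(\cdot\mp\Delta)$, $\bar p=(p_++p_-)/2$ and $\psi=(p_+-p_-)/(p_++p_-)$. The target density is $\bar p\,(1+z\psi)$, and we have $|\psi|\le1$ and $\int\bar p\,\psi=0$.

A draw from $\bar p$ has the form $y=\xi\pm\Delta$ with $\xi\sim p$. Both $y-\Delta$ and $y+\Delta$ lie in $[\xi-1,\xi+1]$, so
\[
|\psi(y)|=\Big|\tanh\Big(\tfrac12\log\frac{p_+(y)}{p_-(y)}\Big)\Big|\le\Delta M(\xi).
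\]
Thus $q:=\P_{\bar p}(|\psi|>\omega/2)\le(2\Delta/\omega)^j\,\E M(\xi)^j$.

Put $\tilde\psi=\psi\,\mathbf 1\{|\psi|\le\omega/2\}$. In each round, draw $y\sim\bar p$ and accept it with probability $(1+\chi\tilde\psi(y)/\omega)/2\in[1/4,3/4]$. All $n$ rounds fail with probability at most $(3/4)^n$, and in that case we output zero.

Given $\chi$, an accepted sample has density proportional to $f_\chi=\bar p\,(1+\chi\tilde\psi/\omega)$. The function $f_\chi$ is within $q/\omega$ in $L^1$ of $\bar p\,(1+\chi\psi/\omega)$, which has integral one. Normalizing $f_\chi$ therefore moves it by at most a further $q/\omega$. Finally, the average of $\bar p\,(1+\chi\psi/\omega)$ over $\chi$ is the target density. \qed

\section{Proofs of results from Section~\ref{sec:applications}}\label{sec:proofs3}

\subsection{Proof of Theorem~\ref{thm:main}(a)}

Suppose that an algorithm $\mathcal A$ achieves weak recovery in time $e^\ell$. We may assume that on every input it stops within that time and returns a unit vector. We use it to contradict Conjecture~\ref{conj}.

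\paragraph{Removing surplus coordinates.} Suppose that $n>k^2/\ell$, which can happen only for a flat prior. Put $n_0=\lfloor k^2/\ell\rfloor\ge k$. An instance in dimension $n_0$ becomes an instance in dimension $n$ if we place it on a random set of coordinates and fill the other entries with noise. Restricting the estimate to that set and normalizing does not reduce its overlap. The value of $\lambda_\star(\ell)$ changes by a factor $1+o(1)$. After replacing $n$ by $n_0$ and halving $\epsilon$, we may therefore assume that
\[
k^2\ge n\ell,\qquad\lambda_\star(\ell)=\sqrt\ell\,(n/\ell)^{r/4}.
\]

\paragraph{Choice of source.} Set
\[
\delta=\frac{\epsilon}{r+8},\qquad m=n^{2r+4},\qquad K=\lceil\sqrt{m\ell}\,\rceil,\qquad\mu^2=n^{-2\delta}\sqrt{n/\ell},\qquad\ell'=\lceil\ell n^\delta\rceil.
\]
Then
\[
\mu^4\Big(\frac{K^2}{m}+\ell'\Big)\Big(\frac1n+\frac{\ell'}{k^2}\Big)=O\Big(\frac{n^{1-4\delta}}{\ell}\cdot\ell n^\delta\cdot\frac{n^\delta}{n}\Big)=O(n^{-2\delta}).
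\]
Also $\ell'\le2n^{\delta-\epsilon}k$ and $k\le K$. So Conjecture~\ref{conj} forbids recovering $\supp(s)$ in time $e^{\ell'}$.

\paragraph{The algorithm for the source.} Let $L=\lceil\log n\rceil$ and $\tau=\log n$. Clone $Y$ into $rL+4$ independent copies of $sa^\top+G$, where $a=w/\sqrt{rL+4}$. Split them into $L$ groups of $r$ copies and four further copies $Y',Y'',Y^{\mathrm{sel}},Y^{\mathrm{fin}}$.
\begin{enumerate}
\item \emph{List the sign vectors.} For even $r$, take only $c=\mathbf 1$. For odd $r$, go through all $\hat s\in\{0,\pm1\}^m$ with $\ell$ nonzero entries, and take $c_b=\sgn\ip{y_b''}{Y'^\top\hat s}$.
\item \emph{List the candidates.} For each $c$, each $\alpha\in[0,1]\cap n^{-r-1}\mathbb Z$ and each group, do the following with fresh randomness. Apply $\mathcal R_c$ to the group and attenuate by $\alpha$. Apply $O^{\otimes r}$, where $O$ is Haar orthogonal for the spherical prior and a uniform signed permutation for the flat prior. Run $\mathcal A$, and record $O^\top$ times its output as a candidate.
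\item \emph{Select.} Take the first candidate $x$ for which at least $K$ entries of $Y^{\mathrm{sel}}x$ exceed $\tau$ in absolute value.
\item \emph{Output} the indices at which $Y^{\mathrm{fin}}x$ exceeds $\tau/4$ in absolute value.
\end{enumerate}
There are at most $(2m)^\ell(n^{r+1}+1)L=e^{O(\ell\log n)}$ candidates. The total running time is $e^{O(\ell\log n)}$, which is below $e^{\ell'}$ for large $n$.

\paragraph{One sign vector gives enough signal.} With probability $1-o(1)$ we have $\|w\|=(1+o(1))\mu$. Condition on $s$ and on such a $w$. Since $n/\ell\ge n^\epsilon$,
\[
\|a\|^2=n^{-2\delta-o(1)}\sqrt{n/\ell}\in[n^\delta,n].
\]
For even $r$ we have $\sigma=K$. For odd $r$, Step 1 includes the guess that equals $s$ on its first $\ell$ nonzero positions. Lemma~\ref{lem:signs} applies to this guess with $t=n^{-2\delta-o(1)}$. It gives $\sigma\ge Kn^{-3\delta}$ with probability $1-o(1)$.

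Condition also on $Y'$ and $Y''$, and fix this $c$. The strength $\Lambda=\sigma\|a\|^r/\sqrt{2m}$ satisfies
\[
\lambda\le n^{-(r+4)\delta}\lambda_\star(\ell)\le\Lambda\le n^r
\]
for large $n$. Hence some $\alpha$ on the grid has $|\alpha\Lambda-\lambda|\le1/n$.

\paragraph{One candidate is accurate.} We have $Kn^r/m=O(n^{-3/2})$, so the error in Theorem~\ref{thm:reduction} is $O(n^{-3/4})$. For this $c$ and $\alpha$, the $L$ attenuated tensors are therefore jointly within total variation distance $o(1)$ of $L$ independent copies of $\lambda v^{\otimes r}+W$, where $v=a/\|a\|$.

The independent matrices $O$ turn these copies into independent instances of~\eqref{eq:target}, with spikes $Ov$ drawn from the prior. The algorithm $\mathcal A$ succeeds on each with probability bounded away from zero, and $L\to\infty$. So with probability $1-o(1)$ some candidate $x$ satisfies
\[
|\ip{a}{x}|\ge\|a\|\,n^{-o(1)}\ge2\tau.
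\]

\paragraph{Selection and output.} Condition on the list of candidates, which is independent of the noise in $Y^{\mathrm{sel}}$ and $Y^{\mathrm{fin}}$. The accurate candidate passes Step 3 with probability at least $1-Ke^{-\tau^2/2}=1-o(1)$.

Now consider a candidate with $|\ip{a}{x}|\le\tau/2$. The entries of $Y^{\mathrm{sel}}x$ are independent, and each exceeds $\tau$ in absolute value with probability at most $2e^{-\tau^2/8}$. This candidate passes with probability at most $(2me^{-\tau^2/8})^K\le e^{-K}$. Since $K\gg\ell\log n$, a union bound shows that with probability $1-o(1)$ no such candidate passes.

The selected candidate thus has $|\ip{a}{x}|>\tau/2$. With probability at least $1-2me^{-\tau^2/32}=1-o(1)$, all $m$ noise entries of $Y^{\mathrm{fin}}x$ are below $\tau/4$ in absolute value. Step 4 then returns exactly $\supp(s)$, contradicting Conjecture~\ref{conj}. \qed

\subsection{Proof of Theorem~\ref{thm:main}(b)}

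Remove surplus coordinates and choose the source as in part (a). Clone $Y$ into $r$ copies, apply $\mathcal R_{\mathbf 1}$, attenuate by $\alpha$, and apply $O^{\otimes r}$. If $Y=G$, Theorem~\ref{thm:reduction} shows that the result is within $o(1)$ of $W$.

In the planted case, the strength before attenuation is $(1+o(1))\Lambda_0$ with probability $1-o(1)$, where
\[
\Lambda_0=\frac{K(\mu/\sqrt r)^r}{\sqrt{2m}}\ge2\lambda
\]
for large $n$. The choice $\alpha=3\lambda/(2\Lambda_0)$ puts the final strength in $[\lambda,2\lambda]$, and the spike $Ov$ is independent of that strength. For a flat prior the strength is exactly $\Lambda_0$, and $\alpha=\lambda/\Lambda_0$ gives exactly $\lambda$. In either case, a test for the tensor yields a test for the source with the same advantage up to $o(1)$. \qed

\subsection{Proof of Theorem~\ref{thm:noise}}

For $z\in\{\pm1\}^n$ and $e=(i_1,\dots,i_r)$, write $z_e=z_{i_1}\cdots z_{i_r}$.

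\paragraph{Part (a).} Start from a Gaussian instance $T$ with Rademacher spike $z/\sqrt n$ and strength $\lambda'=n^{\epsilon/2}\lambda$. By Theorem~\ref{thm:main}, applied with $2\ell$ and a smaller $\epsilon$, weak recovery from $T$ is impossible in time $e^{2\ell}$. Given $z$, the signs $\chi_e=\sgn T_e$ are independent with mean $\omega z_e$, where
\[
\omega=2\Phi(\lambda'n^{-r/2})-1\ge\lambda'n^{-r/2}/2.
\]

For the Rademacher prior put $x_i=1/\sqrt n$. For the spherical prior put $x_i=|g_i|/\|g\|$ with a fresh $g\sim\cN(0,I_n)$. The vector $v$ with entries $v_i=x_iz_i$ has the required prior. With probability $1-o(1)$ we have $\max_ix_i\le(\log n)/\sqrt n$. On this event, the known numbers $\Delta_e=\lambda x_{i_1}\cdots x_{i_r}$ satisfy $\Delta_e/\omega\le n^{-\epsilon/3}$ for large $n$.

Apply Lemma~\ref{lem:twopoint} to each $\chi_e$, with shift $\Delta_e$. Since $1/\omega$ is at most polynomial in $n$, a large fixed $j$ makes the sum of the $n^r$ errors $o(1)$. The result is thus within $o(1)$ of $\lambda v^{\otimes r}$ plus independent noise of density $p$.

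Given a unit estimate $\hat v$, let $u_i=x_i\hat v_i$. Then $\ip{u}{z}=\ip{\hat v}{v}$ and $\|u\|\le(\log n)/\sqrt n$. So $u/\|u\|$ has overlap at least $|\ip{\hat v}{v}|/\log n$ with $z/\sqrt n$. Weak recovery in time $e^\ell$ under noise $p$ would therefore give weak recovery from $T$ in time $e^{2\ell}$, a contradiction.

\paragraph{Part (b).} Now $T_e=\Delta z_e+\xi_e$ with $\Delta=\lambda n^{-r/2}$ and $\xi_e\sim p$. Let $q_\pm=\P(\xi_e>\mp\Delta)$. Draw a sign $\chi_e$ with conditional mean $\mathbf 1\{T_e>0\}-(q_++q_-)/2$. Then $\E\chi_e=\omega z_e$ with $\omega=(q_+-q_-)/2$. Since $p$ is positive and continuous, and since $n^\epsilon\lambda_\star(\ell)\le n^{r/2}$,
\[
\omega\ge c_p\min\{\Delta,1\}\ge c_p\,n^{\epsilon-r/2}\lambda_\star(\ell).
\]
Apply Lemma~\ref{lem:twopoint} with the Gaussian density and shift $n^{\epsilon/2-r/2}\lambda_\star(\ell)$. This produces, up to total variation $o(1)$, a Gaussian instance of strength $n^{\epsilon/2}\lambda_\star(\ell)$. The algorithms quoted after Theorem~\ref{thm:main}, run at level $\lceil\ell/\log^2n\rceil$, solve it in time $e^{o(\ell)}$. \qed

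\subsection{Proof of Proposition~\ref{prop:counter}}

Write $T_e=\Delta z_e+\xi_e$ with $\Delta=\lambda n^{-r/2}$. If $|T_e|>1$, then $\sgn T_e=z_e$. Given $z$, each entry satisfies $|T_e|>1$ independently, with probability
\[
q=\P(\xi_e>1-\Delta)\ge c_\nu\min\{\Delta,1\}^{\nu+1}.
\]
For a suitable $C_\nu$ and large $n$, we have $qn^{r-1}\ge2\log n$. Each such entry gives a linear equation over $\mathbb F_2$ in the signs of $z$. We solve this system by Gaussian elimination.

Consider a vector that differs from $z$ on a set $U$, and let $j=\min\{|U|,n-|U|\}\ge1$. The number of tuples $e$ with an odd number of positions in $U$ is
\[
\frac{n^r}{2}\Big(1-\Big(1-\frac{2|U|}{n}\Big)^r\Big)\ge jn^{r-1}.
\]
So this vector solves the system with probability at most $e^{-qjn^{r-1}}\le n^{-2j}$. There are at most $2n^j$ sets $U$ for each $j$. By a union bound, with probability $1-O(1/n)$ every solution is $z$ or $-z$. \qed

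\subsection{Proof of Corollary~\ref{cor:glm}}

By appending independent covariates and permuting coordinates, we may assume as before that $n\le k^2/\ell$. Then $N\ge n^{r+\epsilon}$.

Let $H(x)=(-1)^r\nabla^r\phi(x)/\phi(x)$ be the Hermite tensor, where $\phi$ is the standard Gaussian density on $\R^n$. For unit $v$ it satisfies $\ip{H(x)}{v^{\otimes r}}=\mathrm{He}_r(\ip{x}{v})$. Viewed as a vector, it also satisfies $\E HH^\top\preceq r!\,I$. Draw $x_1,\dots,x_N$, and let $A$ have rows $H(x_i)/\sqrt{2r!N}$.

Every moment of each entry of $H$ is bounded independently of $n$. Hence $\max_i\|H(x_i)\|^2\le R:=n^{r+\epsilon/2}$ with probability $1-o(1)$. The matrix Chernoff inequality~\cite{Tro12} states the following for independent positive semidefinite $D\times D$ matrices of norm at most $R$. If their sum has expectation of norm at most $S$, then the sum has norm above $2S$ with probability at most $D(e/4)^{S/R}$. Apply it to $H(x_i)H(x_i)^\top\mathbf 1\{\|H(x_i)\|^2\le R\}$ with $S=r!N$. This gives $\|A\|_{\op}\le1$ with probability $1-o(1)$.

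Now take an instance $T$ of~\eqref{eq:target} with $\lambda=\eta\sqrt{2r!N}$, viewed as a column vector. Lemma~\ref{lem:basic}(b) turns it into responses with means $\eta\,\mathrm{He}_r(\ip{x_i}{v})$ and independent standard Gaussian noise. This is a polynomial-time reduction to~\eqref{eq:glm} with error $o(1)$. Theorem~\ref{thm:main}, applied with $2\ell$ and a smaller $\epsilon$, completes the proof. \qed

{\small
\begin{thebibliography}{99}

\bibitem{AGHKT14} A.~Anandkumar, R.~Ge, D.~Hsu, S.~M. Kakade, and M.~Telgarsky. Tensor decompositions for learning latent variable models. \emph{J. Mach. Learn. Res.}, 2014.

\bibitem{BR13} Q.~Berthet and P.~Rigollet. Complexity theoretic lower bounds for sparse principal component detection. \emph{COLT}, 2013.

\bibitem{BGL17} V.~Bhattiprolu, V.~Guruswami, and E.~Lee. Sum-of-squares certificates for maxima of random tensors on the sphere. \emph{APPROX/RANDOM}, 2017.

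\bibitem{BB19} M.~Brennan and G.~Bresler. Optimal average-case reductions to sparse PCA: From weak assumptions to strong hardness. \emph{COLT}, 2019.

\bibitem{BB20} M.~Brennan and G.~Bresler. Reducibility and statistical-computational gaps from secret leakage. \emph{COLT}, 2020.

\bibitem{BBH18} M.~Brennan, G.~Bresler, and W.~Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. \emph{COLT}, 2018.

\bibitem{BH25} G.~Bresler and A.~Harbuzova. Computational equivalence of spiked covariance and spiked Wigner models via Gram--Schmidt perturbation. arXiv:2503.02802, 2025.

\bibitem{BH26} G.~Bresler and A.~Harbuzova. Average-case reductions for $k$-XOR and tensor PCA. arXiv:2601.19016, 2026.

\bibitem{CD21} D.~Choo and T.~d'Orsi. The complexity of sparse tensor PCA. arXiv:2106.06308, 2021.

\bibitem{DKWB24} Y.~Ding, D.~Kunisky, A.~S. Wein, and A.~S. Bandeira. Subexponential-time algorithms for sparse PCA. \emph{Found. Comput. Math.}, 24:865--914, 2024.

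\bibitem{DH24} R.~Dudeja and D.~Hsu. Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. \emph{Ann. Statist.}, 52:131--156, 2024.

\bibitem{Has20} M.~B. Hastings. Classical and quantum algorithms for tensor principal component analysis. \emph{Quantum}, 2020.

\bibitem{HSV20} G.~Holtzman, A.~Soffer, and D.~Vilenchik. A greedy anytime algorithm for sparse PCA. \emph{COLT}, 2020.

\bibitem{HKPRSS17} S.~B. Hopkins, P.~K. Kothari, A.~Potechin, P.~Raghavendra, T.~Schramm, and D.~Steurer. The power of sum-of-squares for detecting hidden structures. \emph{FOCS}, 2017.

\bibitem{HSS15} S.~B. Hopkins, J.~Shi, and D.~Steurer. Tensor principal component analysis via sum-of-square proofs. \emph{COLT}, 2015.

\bibitem{KX26} P.~K. Kothari and J.~Xu. Smooth trade-off for tensor PCA via sharp bounds for Kikuchi matrices. \emph{SODA}, 2026.

\bibitem{Kun25} D.~Kunisky. Low coordinate degree algorithms I: Universality of computational thresholds for hypothesis testing. \emph{Ann. Statist.}, 53:774--801, 2025.

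\bibitem{KWB19} D.~Kunisky, A.~S. Wein, and A.~S. Bandeira. Notes on computational hardness of hypothesis testing: Predictions using the low-degree likelihood ratio. arXiv:1907.11636, 2019.

\bibitem{LBP25} M.~Lou, G.~Bresler, and A.~Pananjady. Efficient reductions from a Gaussian source with applications to statistical-computational tradeoffs. arXiv:2510.07250, 2025.

\bibitem{LZ20} Y.~Luo and A.~R. Zhang. Open problem: Average-case hardness of hypergraphic planted clique detection. \emph{COLT}, 2020.

\bibitem{MW15} Z.~Ma and Y.~Wu. Computational barriers in minimax submatrix detection. \emph{Ann. Statist.}, 43:1089--1116, 2015.

\bibitem{Mao26} S.~Mao. The polynomial-time low-degree conjecture is false. arXiv:2607.20318, 2026.

\bibitem{Mik22} D.~Mikulincer. A CLT in Stein's distance for generalized Wishart moments and higher-order tensors. \emph{Int. Math. Res. Not.}, 2022.

\bibitem{MR14} A.~Montanari and E.~Richard. A statistical model for tensor PCA. \emph{NeurIPS}, 2014.

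\bibitem{RRS17} P.~Raghavendra, S.~Rao, and T.~Schramm. Strongly refuting random CSPs below the spectral threshold. \emph{STOC}, 2017.

\bibitem{Tro12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12:389--434, 2012.

\bibitem{WEM19} A.~S. Wein, A.~El~Alaoui, and C.~Moore. The Kikuchi hierarchy and tensor PCA. \emph{FOCS}, 2019.

\bibitem{ZX18} A.~Zhang and D.~Xia. Tensor SVD: Statistical and computational limits. \emph{IEEE Trans. Inform. Theory}, 2018.

\end{thebibliography}}

\appendix

\section{Evidence for the hardness conjecture}\label{app:lowdeg}

The following calculation is of the same type as the one in~\cite{DKWB24}. We include it to cover every aspect ratio and both priors. It is not used in the proofs above.

\begin{proposition}
Under~\eqref{eq:hard}, let $\mathcal L^{\le2\ell}$ be the projection of the likelihood ratio of $Y$ against $G$ onto polynomials of degree at most $2\ell$. Its squared norm under the law of $G$ is $1+O(n^{-c})$.
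\end{proposition}

\begin{proof}
Let $(s',w')$ be an independent copy of $(s,w)$. By~\cite[Theorem~2.6]{KWB19} and symmetry, the squared norm equals
\[
\sum_{j=0}^{\ell}\frac{\E\ip{s}{s'}^{2j}\;\E\ip{w}{w'}^{2j}}{(2j)!}.
\]
Let $Q=|\supp(s)\cap\supp(s')|$. Given that at most $j-1$ specified elements of $\supp(s)$ lie in $\supp(s')$, the conditional mean of $Q$ is at most $j-1+K^2/m$. By induction, $\E Q^j\le(K^2/m+j)^j$. Since $\ip{s}{s'}$ is a sum of $Q$ independent signs,
\[
\E\ip{s}{s'}^{2j}\le(2j-1)!!\,(K^2/m+j)^j.
\]
For a flat prior, the same argument gives
\[
\E\ip{w}{w'}^{2j}\le(2j-1)!!\,\mu^{4j}(1/n+j/k^2)^j.
\]
For Gaussian $w$, this moment equals $(2j-1)!!\,(\mu^2/n)^{2j}\prod_{i<j}(n+2i)$. By the AM--GM inequality it obeys the same bound with $k=n$. Finally, $((2j-1)!!)^2\le(2j)!$, so by~\eqref{eq:hard} the $j$-th term is at most $n^{-cj}$.
\end{proof}

\end{document}
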